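# Tsirelson's space is arbitrarily distortable, and its dual is not

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Figiel–Johnson Tsirelson space $T$ is arbitrarily distortable. We also prove that every infinite-dimensional subspace of Tsirelson's original space $T^*$ has distortion constant exactly $2$. Thus there is a distortable Banach space with no arbitrarily distortable subspace. These results answer two questions stated by Schlumprecht in 1991.

## 1. Introduction

All spaces are real. For an equivalent norm $\nu$ on an infinite-dimensional Banach space $X$, put
$$d(X,\nu)=\inf_Y\ \sup\{\nu(x)/\nu(y):x,y\in Y,\ \|x\|=\|y\|=1\},\qquad d(X)=\sup_\nu d(X,\nu),$$
where $Y$ ranges over the infinite-dimensional subspaces. The space is *distortable* if $d(X)>1$, and *arbitrarily distortable* if $d(X)=\infty$.

For $0<\theta<1$, let $T_\theta=T[\mathcal S_1,\theta]$ be Tsirelson's space in the form of Figiel and Johnson [FJ], and let $T=T_{1/2}$. Its dual $T^*$ is the space of [Ts].

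Schlumprecht [S] constructed the first arbitrarily distortable space and stated two problems.

1. Is $T$ arbitrarily distortable?
2. Is every distortable space arbitrarily distortable?

See also [M], [OTW], and Problems 11 and 12 of [DLT].

### Previous results

James [J] proved that $c_0$ and $\ell_1$ are not distortable. Odell and Schlumprecht [OS] proved that $\ell_p$ is arbitrarily distortable for $1<p<\infty$. A space with no arbitrarily distortable subspace must contain an unconditional asymptotic $\ell_p$ or $c_0$ subspace, and must contain the spaces $\ell_1^n$ uniformly [MT, M, TJ]. These results leave both $T$ and $T^*$ undecided, as Maurey notes in [M].

Arbitrary distortion is known for many mixed Tsirelson spaces, beginning with [AD]. Write $\theta=\lim\theta_n^{1/n}$. Androulakis and Odell [AO] proved it for regular spaces $T[(\mathcal S_n,\theta_n)_n]$ with $\theta_n/\theta^n\to0$. Kutzarova, Manoussakis and Pelczar-Barwacz [KMP] proved it for the modified spaces with $\theta_n/\theta^n\searrow0$. The space $T_\theta$ is the excluded case $\theta_n=\theta^n$.

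To my knowledge, the best bound for $T$ was $d(T)\ge2$; see [OTW, Proposition 2.7]. Several natural families of renormings were shown to distort $T$ only boundedly [OTW, OT]. No space with $1<d(X)<\infty$ was known.

### New results

**Theorem A.** *For every $0<\theta<1$, the space $T_\theta$ is arbitrarily distortable.*

**Theorem B.** *For every $0<\theta<1$ and every infinite-dimensional closed subspace $X$ of $T_\theta^*$, we have $d(X)=1/\theta$.*

So Problem 1 has a positive answer and Problem 2 a negative one. Moreover, every number in $(1,\infty)$ is the distortion constant of a reflexive space.

Theorem A follows from a general criterion. Consider two properties of a 1-unconditional basis.

**(B) Blocking principle.** There is $B\ge1$ such that $\|\sum x_j\|\le B\|\sum y_j\|$ whenever $I_1<\dots<I_k$ are intervals, $x_j,y_j$ are supported in $I_j$, and $\|x_j\|\le\|y_j\|$ for all $j$.

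**(L) Lower estimate.** There are $1\le q<\infty$ and $M\geq 1$ such that $(\sum\|x_j\|^q)^{1/q}\le M\|\sum x_j\|$ for disjointly supported vectors.

We can arrange $M=1$ by passing to the equivalent norm $\sup(\sum_j\|E_jx\|^q)^{1/q}$, where the supremum is over disjoint sets $E_j$. This preserves (B), with another constant, and does not affect arbitrary distortability.

**Theorem C.** *Let $X$ have a 1-unconditional basis satisfying (B), and (L) with $M=1$. Suppose that $X$ does not contain $\ell_1$. Let $1>\varepsilon_1\ge\varepsilon_2\ge\dots>0$. There are seminorms $p_k\le\|\cdot\|$ such that, for each $k$, every block subspace contains a unit vector $x$ with*
$$p_k(x)\ge1-\varepsilon_k,\qquad p_l(x)\le2\varepsilon_{\min(k,l)}\quad(l\ne k).$$
*In particular, $X$ is arbitrarily distortable.*

The criterion also applies to $\ell_p$, $1<p<\infty$, and gives a direct proof of the Odell–Schlumprecht theorem.

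### Method and credit

The starting point is the method of [KMP, Section 2], which builds on [AD, AO]. Suitable averages force every functional to act at a prescribed depth. Pieces of a functional can then be replaced by other pieces, using Tsirelson-type estimates.

In [KMP], distortion comes from the loss $\theta_n/\theta^n$. In $T_\theta$ there is no such loss. We instead attach to each coordinate of a functional a sparse set of scales, and use averages to move one of these scales to a prescribed position. The replacement argument shows that these sets are stable.

The use of a recursion running from the leaves of a tree to its root was suggested by Moore's work on idempotent means [Mo]. The proof of Theorem B combines a sharp replacement estimate with a stabilization argument in the style of Gowers [G].

## 2. Notation and estimates in $T_\theta$

We identify vectors and functionals with their coefficient sequences. The letters $f,g,h$ denote functionals, and $\|f\|$ is the dual norm. We write $Ex$ for the restriction of $x$ to $E\subset\mathbb N$. Relations such as $x<y$ and $n\le x$ refer to supports. A sequence *starts* at the minimum of its support.

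A *block subspace* is the algebraic span of an infinite block sequence. Every infinite-dimensional subspace contains an arbitrarily small perturbation of a block sequence. It therefore suffices to consider block subspaces throughout.

Let $K\subset c_{00}$ be the smallest set that contains all $\pm e_i^*$ and contains
$$\theta(f_1+\dots+f_k)\quad\text{whenever } f_1,\dots,f_k\in K \text{ and } k\le f_1<\dots<f_k.$$
The *height* of an element is the number of rounds needed to generate it. The set $K\cup\{0\}$ is closed under restrictions and changes of signs.

The space $T_\theta$ is the completion of $c_{00}$ under $\|x\|=\sup_{f\in K}f(x)$. Its basis is normalized and 1-unconditional. We use the classical fact that $T_\theta$ is reflexive [FJ, CS].

Define the equivalent 1-unconditional norms
$$\|x\|_{(N)}=\sup\Big\{\sum_{j=1}^k\|E_jx\|:\ k\le N,\ E_1<\dots<E_k\text{ intervals}\Big\}.$$
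Their dual norms satisfy $\|f\|_{(N)}^*\le\|f\|$. We have
$$\|x\|_{((2^s-1)n)}\le\theta^{-1}\|x\|_{(s)}\qquad\text{if }x\ge n.\tag{1}$$
For $s=1$ this follows from the definition of $K$. In general, split the nonzero pieces into consecutive groups of sizes $n,2n,\dots,2^{s-1}n$, stopping when they run out. The group of size at most $2^ln$ starts at or after $2^ln$, so the case $s=1$ applies to it.

Lemma 1(a) is the blocking principle of Casazza, Johnson and Tzafriri [CJT], and Lemma 2 is also known; see [CS]. We include proofs valid for all $\theta$.

Call intervals $I_j=[m_j,M_j]$, $j\ge1$, *lacunary* if an integer $M_0\ge1$ is given and $m_j\ge2M_{j-1}$ for all $j$.

**Lemma 1.** *Let $I_j=[m_j,M_j]$ be finitely many successive intervals, and let $x_j\in T_\theta$ be supported in $I_j$.*

*(a) We have*
$$\Big\|\sum\|x_j\|e_{m_j}\Big\|\le\Big\|\sum x_j\Big\|\le(1+3/\theta)\Big\|\sum\|x_j\|e_{m_j}\Big\|.$$
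*In particular, $T_\theta$ satisfies (B).*

*(b) If the intervals are lacunary, then*
$$\Big\|\sum x_j\Big\|\le\max_j\|x_j\|+\Big\|\sum\|x_j\|_{(M_{j-1})}e_{m_j}\Big\|.$$

*Proof.* In an element of $K$ supported on $\{m_j\}$, replace each $e_{m_j}^*$ by an element of $K$ supported in $I_j$ that almost norms $x_j$. The result lies in $K$. This proves the left inequality in (a).

For a set $G$ of indices, put
$$x_G=\sum_{j\in G}x_j,\qquad y_G=\sum_{j\in G}\|x_j\|e_{m_j},\qquad z_G=\sum_{j\in G}\|x_j\|_{(M_{j-1})}e_{m_j},$$
where $z_G$ is used only in the lacunary case. Let $f\in K$ be supported in $\bigcup I_j$, and let $p(f)$ be the index of the interval in which $f$ starts. We claim that, for $G>p(f)$,
$$|f(x_G)|\le\theta^{-1}\|y_G\|_{(3)},\qquad\text{and in the lacunary case}\quad |f(x_G)|\le\|z_G\|.$$
Adding the term $|f(x_{p(f)})|\le\max\|x_j\|$ then proves both upper estimates.

We induct on the height. The case $f=\pm e_i^*$ is trivial. Let $f=\theta\sum_{l=1}^kf_l$, so that $k\le M_{p(f)}$. Put
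$$P=G\cap\{p(f_1),\dots,p(f_k)\},\qquad G_l=\{j\in G:p(f_l)<j<p(f_{l+1})\},$$
with $p(f_{k+1})=\infty$. The sets $G_l$ and the singletons of $P$ partition $G$ into at most $2k$ successive sets. For $j\in G_l$, only $f_l$ can meet $I_j$. Hence
$$|f(x_G)|\le\sum_{j\in P}|f(x_j)|+\theta\sum_l|f_l(x_{G_l})|.$$
By induction and (1), this is at most
$$\sum_{j\in P}\|x_j\|+\sum_l\|y_{G_l}\|_{(3)}\le\|y_G\|_{(4k)}\le\theta^{-1}\|y_G\|_{(3)}.$$
In the lacunary case, use $|f(x_j)|\le\theta\|x_j\|_{(k)}\le\theta\|x_j\|_{(M_{j-1})}$ for $j\in P$. This gives the bound $\theta\|z_G\|_{(2k)}$, which is at most $\|z_G\|$ because $z_G\ge2k$. ∎

**Lemma 2.** *The space $T_\theta$ satisfies (L) with $q=2$.*

*Proof.* Given $N$, choose $s=O(\log(N+1))$ with $(s+1)(N+1)\le2^s-1$. Let $x\in c_{00}$, and let $\mathcal F\subset K$ have at most $N$ elements. We claim that if all of them start before an interval $E$, then
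$$\sum_{i\in E}\max_{f\in\mathcal F}|f(i)x(i)|\le\|Ex\|_{(s)}.\tag{2}$$

Induct on the maximal height, and put $n=\min E$. Elements $\pm e_i^*$ vanish on $E$ and can be discarded. Each other element has the form $\theta\sum_{l\le k}f_l$ with $k<n$. Let $P$ consist of the points of $E$ at which one of these $f_l$ starts. Then $|P|\le Nn$, and $E\setminus P$ is a union of at most $Nn+1$ disjoint intervals $E'$.

For each $f$ and $E'$, at most one $f_l$ is nonzero on $E'$, and it starts before $E'$. By induction and (1), the left side of (2) is at most
$$\theta\sum_{i\in P}|x(i)|+\theta\sum_{E'}\|E'x\|_{(s)}\le\theta\|Ex\|_{((s+1)(N+1)n)}\le\|Ex\|_{(s)}.$$

For an arbitrary $\mathcal F\subset K$ of size at most $N$, remove the starting points of its elements from $\mathbb N$ and apply (2) on the remaining intervals. Using (1) with $n=1$, we get
$$\sum_i\max_{f\in\mathcal F}|f(i)x(i)|\le\|x\|_{((s+1)(N+1))}\le(s/\theta)\|x\|.$$
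Now let $x=\sum x_j$ be a disjoint sum, ordered by decreasing norms. Taking almost norming functionals for $x_1,\dots,x_N$ gives $N\|x_N\|\le(s/\theta)\|x\|$. Since $\log(N+1)/N$ is square summable, the lemma follows. ∎

By Lemmas 1 and 2 and reflexivity, Theorem A follows from Theorem C.

## 3. Proof of Theorem C

Throughout this section $X$ satisfies the hypotheses of Theorem C, and all functionals are finitely supported.

### 3.1. A maximal inequality

The dual norm satisfies (B) with the same constant. Indeed, let $f_j,g_j$ be supported in $I_j$ with $\|f_j\|\le\|g_j\|$, and let $\|x\|\le1$. Choose $y_j$ supported in $I_j$ with $\|y_j\|=\|I_jx\|$ and $g_j(y_j)=\|g_j\|\|y_j\|$. Then
$$\sum f_j(x)\le\sum g_j(y_j)\le B\Big\|\sum g_j\Big\|.$$

**Lemma 3.** *For functionals $f,g$ and $\eta>0$, let*
$$E=\{i\in\operatorname{supp}f:\ \|[t,i]f\|<\eta\|[t,i]g\|\text{ for some }t\le i\}.$$
*Then $\|Ef\|\le B\eta\|g\|$.*

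*Proof.* Take the largest $i\in E$ and a witnessing interval $[t,i]$. Repeat with $E\cap[1,t)$. This covers $E$ by disjoint intervals $J$ with $\|Jf\|<\eta\|Jg\|$. Apply (B) in the dual. ∎

We also use the following observation. If $\|x\|\le1$, then
$$\sum\{|f(i)x(i)|:\ i\ge m,\ \|[m,i]f\|\le c\}\le c.\tag{3}$$
Indeed, these indices form an interval on which $f$ has norm at most $c$.

### 3.2. Orbits

For $i\in\operatorname{supp}f$ and integers $1\le t\le i$, put
$$\rho(t)=\rho_{f,i}(t)=\|[t,i]f\|.$$
This is nonincreasing in $t$. Define numbers $r_k=r_k(f,i)>0$ by
$$r_0=\rho(i),\qquad r_{k+1}=\max_{1\le t\le i}\min\{\rho(t),\,t\,r_k\}.$$
The *orbit* of $(f,i)$ is $O(f,i)=\{r_k:k\ge0\}$. It has the following properties.

**(O1)** We have $r_k\le r_{k+1}\le\rho(1)$.

**(O2)** If $\rho_{f,i}\le c\rho_{g,i}$, then $r_k(f,i)\le c\,r_k(g,i)$ for every $k$. Also $O(cf,i)=c\,O(f,i)$ for $c>0$.

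**(O3)** For $m\le i$ and $n<i$,
$$\min\{\rho(m),mr_k\}\le r_{k+1}\le\max\{nr_k,\rho(n+1)\}.$$

**(O4)** If $m\le i\le m'$ and $g=[m,m']f$, then $r_k(g,i)=\min\{r_k(f,i),\rho_{f,i}(m)\}$.

**(O5)** If $f\ge m$ and $\|f\|\le1$, then $O(f,i)$ has at most two points in $[1/m,\infty)$.

Properties (O1) and (O2) follow by induction. For (O3), take $t=m$ for the lower bound, and separate $t\le n$ from $t>n$ for the upper bound. Property (O4) follows by induction from $\rho_{g,i}(t)=\min\{\rho_{f,i}(t),\rho_{f,i}(m)\}$ and $t\ge1$. For (O5), if $r_k\ge1/m$, then (O3) gives $r_{k+1}\ge\rho(m)=\rho(1)$, so all later terms equal $\rho(1)$.

For $W\subset(0,\infty)$, define
$$\operatorname{hit}_W(f,x)=\sum_{O(f,i)\cap W\ne\emptyset}|f(i)x(i)|,\qquad
\operatorname{miss}_W(f,x)=\sum_{O(f,i)\cap W=\emptyset}|f(i)x(i)|,$$
where the sums run over $i\in\operatorname{supp}f$. Both are seminorms in $x$, bounded by $\|f\|\|x\|$.

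**Definition.** A finitely supported unit vector $u>n$ is *$(n,W,\varepsilon)$-marked* if
$$\operatorname{miss}_W(f,u)\le\varepsilon\quad\text{for every }f\text{ with }\|(n,\max\operatorname{supp}u]f\|\le1.$$

There is no condition on the first $n$ coordinates of $f$. By (O2), such a vector satisfies, for all $\lambda>0$,
$$\operatorname{miss}_{\lambda W}(f,u)\le\varepsilon\lambda\quad\text{whenever }\|(n,\max\operatorname{supp}u]f\|\le\lambda.\tag{4}$$

We first find marked vectors for a window $W$ that depends on the subspace. We then move the window by averaging, and finally remove the dependence on the subspace.

### 3.3. Construction of marked vectors

**Lemma 4.** *For every block subspace $Y$ and $0<\delta<1$, there is $0<\beta<1$ such that $Y$ contains an $(n,[\beta,1],\delta)$-marked vector for every $n$.*

*Proof.* We first claim that there is $\beta\in(0,\delta/2]$ with the following property. For every $n$ there is a unit vector $u\in Y$, $u>n$, such that
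$$\operatorname{hit}_{[1/n,\beta]}(g,u)\le\delta/2\quad\text{whenever }\|g\|\le1\text{ and }g\ge\min\operatorname{supp}u.\tag{5}$$
Here the interval is empty if $1/n>\beta$.

Suppose not. For each $\beta\in(0,\delta/2]$, choose $n(\beta)$ for which no such $u$ exists. Necessarily $1/n(\beta)\le\beta$. Fix $N$ with $N^{1/q}\delta/4>2$, and put $\eta=\delta/(4BN)$. Choose $\beta_1>\dots>\beta_N$ decreasing so quickly that the intervals
$$W_a^+=[\eta/n(\beta_a),\ \beta_a/\eta]$$
are pairwise disjoint. Put $W_a=[1/n(\beta_a),\beta_a]$.

Take a unit vector $u\in Y$ starting at some $m>\max_a n(\beta_a)/\eta$. For each $a$ there is $g_a\ge m$ with $\|g_a\|\le1$ and $\operatorname{hit}_{W_a}(g_a,u)>\delta/2$. Let $S_a$ be the set of $i\in\operatorname{supp}g_a$ such that $O(g_a,i)$ meets $W_a$ and
$$\|[t,i]g_a\|\ge\eta\|[t,i]g_b\|\qquad\text{for all }t\le i,\ b\le N.$$
By Lemma 3,
$$\|S_au\|\ge\sum_{i\in S_a}|g_a(i)u(i)|>\delta/2-NB\eta=\delta/4.$$

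If $i\in S_a\cap S_b$, then (O2) shows that $O(g_a,i)$ meets $W_b^+\subset[1/m,\infty)$. By (O5), each $i$ therefore belongs to at most two of the sets $S_a$. So we can write $S_a=S_a'\cup S_a''$, where each of the families $(S_a')$ and $(S_a'')$ is pairwise disjoint. By (L) and Minkowski's inequality,
$$N^{1/q}\delta/4\le\Big(\sum_a\|S_au\|^q\Big)^{1/q}\le2.$$
This contradiction proves the claim.

We now show that a vector $u$ as in (5) is $(n,[\beta,1],\delta)$-marked. Let $[m,m']$ be the smallest interval containing its support, so $m\ge n+1\ge2$. Suppose that $\|(n,m']f\|\le1$, and put $g=[m,m']f$. Consider $i\in\operatorname{supp}g$ such that
$$\rho_{f,i}(m)>\beta\qquad\text{and}\qquad O(g,i)\cap[1/n,\beta]=\emptyset.\tag{6}$$
Write $r_k=r_k(f,i)$. Since $r_{k+1}\ge\min\{\rho_{f,i}(m),2r_k\}$, there is a first $k$ with $r_k>\beta$.

If $k=0$, then $r_k\le1$. If $k>0$, then $r_{k-1}\le\beta<\rho_{f,i}(m)$, so $r_{k-1}\in O(g,i)$ by (O4). Hence $r_{k-1}<1/n$, and (O3) gives
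$$r_k\le\max\{nr_{k-1},\rho_{f,i}(n+1)\}\le1.$$
In both cases $O(f,i)$ meets $[\beta,1]$. By (3) and (5), the indices that fail (6) contribute at most $\beta+\delta/2\le\delta$ to $\sum|f(i)u(i)|$. ∎

For $0<\varepsilon<1$, put
$$C(\varepsilon)=2qB\varepsilon^{-q},\qquad\delta(\varepsilon)=\varepsilon/C(\varepsilon).$$
The next lemma is our form of the principle that averages force functionals to act at a prescribed depth. In $T_\theta$, depth $k$ corresponds to a scale $\lambda$ comparable to $\theta^k$.

**Lemma 5.** *Suppose that a block subspace $Y$ contains an $(n,W,\delta(\varepsilon))$-marked vector for every $n$. Then it contains an $(n,\lambda W,2\varepsilon)$-marked vector for every $n$ and every $0<\lambda\le1$.*

*Proof.* Write $C=C(\varepsilon)$ and $\delta=\delta(\varepsilon)$. Put $n_0=n$. Successively choose an $(n_{j-1},W,\delta)$-marked vector $u_j\in Y$, and put $n_j=\max\operatorname{supp}u_j$ and $I_j=(n_{j-1},n_j]$. Let
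$$s_N=\max\Big\{\sum_{j\le N}a_j:\ \Big\|\sum_{j\le N}a_ju_j\Big\|\le1\Big\}.$$
Then $s_1=1$ and $s_{N+1}\le s_N+1$. Also $s_N\to\infty$, since $X$ does not contain $\ell_1$. As $C\ge2$, we can choose $N$ with
$$C/(2\lambda)\le s_N\le C/\lambda.$$
Let $x=\sum_{j\le N}a_ju_j$ attain the maximum. Then $\|x\|=1$ and all $a_j\ge0$.

Suppose that $\|(n,\max\operatorname{supp}x]f\|\le1$, and let $G=\{j:a_j>0,\ \|I_jf\|>\lambda\}$. For $j\in G$, choose a unit vector $y_j$ supported in $I_j$ with $f(y_j)>\lambda$. By (B),
$$\lambda\sum_{j\in G}a_j\le\Big\|\sum_{j\in G}a_jy_j\Big\|\le B.$$
The definition of $s_N$ now gives
$$\Big\|\sum_{j\notin G}a_ju_j\Big\|\ge\frac{s_N-B/\lambda}{s_N}\ge1-\frac{2B}{C}.$$
By (L) with $M=1$,
$$\Big\|\sum_{j\in G}a_ju_j\Big\|^q\le1-(1-2B/C)^q\le2qB/C=\varepsilon^q.$$
Applying (4) to the remaining terms, we obtain
$$\operatorname{miss}_{\lambda W}(f,x)\le\varepsilon+\delta\lambda s_N\le2\varepsilon.\qquad∎$$

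**Lemma 6.** *Every block subspace $Y$ contains an $(n,[\varepsilon,1],3\varepsilon)$-marked vector, for every $n$ and $0<\varepsilon<1$.*

*Proof.* Let $\beta$ be given by Lemma 4 for $Y$ and $\delta(\varepsilon)$. Choose an integer $m\ge n/\beta$. Lemma 5 with $\lambda=1/n$ gives an $(m,[\beta/n,1/n],2\varepsilon)$-marked vector $v\in Y$.

Suppose that $\|(n,\max\operatorname{supp}v]f\|\le1$. Let $i\in\operatorname{supp}v\cap\operatorname{supp}f$ satisfy $\rho_{f,i}(m)>\varepsilon$ and $r_k(f,i)\in[\beta/n,1/n]$ for some $k$. Then $mr_k\ge1$ and $nr_k\le1$. By (O3),
$$\varepsilon\le\min\{\rho(m),mr_k\}\le r_{k+1}\le\max\{nr_k,\rho(n+1)\}\le1.$$
So $O(f,i)$ meets $[\varepsilon,1]$. By (3) and the choice of $v$, the other indices contribute at most $\varepsilon+2\varepsilon$ to $\sum|f(i)v(i)|$. ∎

### 3.4. The distorting norms

Put $\beta_k=\delta(\varepsilon_k/2)/3$. Choose $0<\lambda_k\le\varepsilon_k$ with $\lambda_{k+1}<\beta_k\lambda_k$, and integers $n_k\ge1/(\beta_k\lambda_k)$. Define
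$$W_k=[\beta_k\lambda_k,\lambda_k],\qquad
p_k(x)=\sup\{\operatorname{hit}_{W_k}(f,x):\ f>n_k,\ \|f\|\le1\}.$$
Each $p_k$ is a seminorm bounded by $\|\cdot\|$.

Fix $k$ and a block subspace $Y$. By Lemma 6, $Y$ contains $(n,[\beta_k,1],\delta(\varepsilon_k/2))$-marked vectors for all $n$. By Lemma 5, it contains an $(n_k,W_k,\varepsilon_k)$-marked vector $x$. A norming functional supported on $\operatorname{supp}x$ shows that $p_k(x)\ge1-\varepsilon_k$.

Let $l\ne k$, and put $a=\min(k,l)$ and $b=\max(k,l)$. Take $f>n_l$ with $\|f\|\le1$. Suppose that $i\in\operatorname{supp}f\cap\operatorname{supp}x$ and that $O(f,i)$ meets both $W_k$ and $W_l$. Then $i>n_b$, some $r_j$ lies in $W_b$, and a later term lies in $W_a$. Therefore
$$\lambda_a\ge r_{j+1}\ge\min\{\rho_{f,i}(n_b),\,n_br_j\}.$$
Since $n_br_j\ge1>\lambda_a$, we get $\rho_{f,i}(n_b)\le\lambda_a$. By (3), these indices contribute at most $\lambda_a$. Thus
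$$\operatorname{hit}_{W_l}(f,x)\le\operatorname{miss}_{W_k}(f,x)+\lambda_a\le2\varepsilon_a,$$
and so $p_l(x)\le2\varepsilon_a$.

Finally, consider the equivalent norm $\nu=p_1+\varepsilon_1\|\cdot\|$. Taking $k=1$ and $k=2$, we find unit vectors $x,y$ in every block subspace with $\nu(x)\ge1$ and $\nu(y)\le3\varepsilon_1$. Hence $d(X,\nu)\ge1/(3\varepsilon_1)$. Since $\varepsilon_1$ is arbitrary, Theorems C and A are proved. ∎

## 4. Proof of Theorem B

We now work in $T_\theta^*$, whose dual is $T_\theta$.

### 4.1. The lower bound

This part is a dual version of the known distortion of $T$. Let $Y$ be a block subspace of $T_\theta^*$, and let $0<\varepsilon<1$.

We first show that, for every $n$, $Y$ contains a unit vector $f$ with
$$\|f\|_{(n)}^*\ge1-\varepsilon.\tag{7}$$
By James's blocking argument, for every $m$ there are unit vectors $g_1<\dots<g_m$ in $Y$ with $\|\sum g_j\|\le1+\varepsilon$. Otherwise, by iteration and unconditionality, every sum of $m^k$ successive unit vectors of $Y$ would have norm at least $(1+\varepsilon)^k$. But by (1), such a sum has norm at most $1/\theta$ if it starts after $m^k$.

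Choose unit vectors $y_j$ norming $g_j$ and supported on $\operatorname{supp}g_j$. For successive intervals $E_1,\dots,E_n$, at most $m+n$ of the vectors $E_ly_j$ are nonzero. So $\|\sum y_j\|_{(n)}\le m+n$, and $\|\sum g_j\|_{(n)}^*\ge m/(m+n)$. Normalizing gives (7) for large $m$.

Fix $N\ge1/\theta$. Applying (7) in tails of $Y$, choose lacunary intervals $I_1,\dots,I_N$ and unit vectors $f_j\in Y$ supported in $I_j$ with $\|f_j\|^*_{(M_{j-1})}\ge1-\varepsilon$. Take $x_j$ supported in $I_j$ with $\|x_j\|_{(M_{j-1})}=1$ and $f_j(x_j)\ge1-\varepsilon$. By Lemma 1(b),
$$\Big\|\sum x_j\Big\|\le1+\Big\|\sum e_{m_j}\Big\|\le1+\theta N.$$
Consequently
$$\Big\|\sum f_j\Big\|\ge\frac{(1-\varepsilon)N}{1+\theta N},\qquad\text{while}\qquad\Big\|\sum f_j\Big\|_{(N)}^*\le1.$$
Together with (7) for $n=N$, this gives $d(T_\theta^*,\|\cdot\|_{(N)}^*)\ge N/(1+\theta N)$. The bound passes to subspaces. Letting $N\to\infty$ proves $d(X)\ge1/\theta$.

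### 4.2. Two preparatory lemmas

**Lemma 7.** *Let $(g_k)$ be a block sequence in $T_\theta^*$ with $\|g_k\|\ge1$, and let $R,\delta>0$. Its span has a block subspace $Z$ such that every $\sum c_kg_k\in Z$ of norm at most $R$ satisfies $\max|c_k|\le\delta$.*

*Proof.* Since $T_\theta^*$ does not contain $c_0$, there are successive finite sets $G_j$ with $\|\sum_{k\in G_j}g_k\|\ge R/\delta$. Let $Z$ be the span of these sums, and use unconditionality. ∎

**Lemma 8.** *For every $\varepsilon>0$ there is $\eta>0$ with the following property. Let $I_j$ be finitely many lacunary intervals, and let $f_j,g_j$ be supported in $I_j$ with*
$$\|g_j\|\le\|f_j\|_{(M_{j-1})}^*\le\eta.$$
*Then $\|\sum g_j\|\le(1+\varepsilon)\|\sum f_j\|+\varepsilon$.*

*Proof.* Let $x$ be a unit vector norming $\sum g_j$. Put $b_j=\|I_jx\|$ and $c_j=\|f_j\|^*_{(M_{j-1})}$. Then $\|\sum g_j\|\le\sum b_jc_j$.

By Lemma 2, the number of $j$ with $b_j>\varepsilon$ is at most some $L=L(\varepsilon,\theta)$. With $\eta=\varepsilon/L$, these indices contribute at most $\varepsilon$.

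For each remaining $j$, choose $x_j$ supported in $I_j$ with $\|x_j\|_{(M_{j-1})}=b_j$ and $f_j(x_j)=b_jc_j$. Lemma 1(a) gives $\|\sum b_je_{m_j}\|\le1$, so Lemma 1(b) gives $\|\sum x_j\|\le\varepsilon+1$. These indices therefore contribute at most $(1+\varepsilon)\|\sum f_j\|$. ∎

### 4.3. Stabilization

Let $\nu$ be an equivalent norm on a block subspace of $T_\theta^*$, and fix $0<\varepsilon<1$. The plan is to build vectors on which $\nu$ is almost maximal one piece at a time, with the size of each piece prescribed. We then put the pieces for all possible prescriptions into a single block sequence.

Choose a block subspace $Y_0$ for which the supremum of $\nu$ on the unit sphere is nearly minimal. After rescaling $\nu$, we may assume that:

- $\nu(f)\le\|f\|$ for $f\in Y_0$;
- every block subspace of $Y_0$ contains a unit vector $f$ with $\nu(f)>1-\varepsilon$.

Let
$$\Phi=\{x\in T_\theta:\ \|x\|\le1,\ |f(x)|\le\nu(f)\text{ for all }f\in Y_0\}.$$
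By the Hahn–Banach theorem and reflexivity, $\nu(f)=\max_{x\in\Phi}f(x)$ for $f\in Y_0$.

In the separable space $\mathcal E=T_\theta^*\oplus_1T_\theta$, put
$$\mathcal P=\{(f,x):\|f\|\le1,\ x\in\Phi,\ f(x)\ge1-\varepsilon\},\qquad F(\xi)=\operatorname{dist}(\xi,\mathcal P).$$
For a block subspace $Y\subset Y_0$, let $\mathcal T_n(Y)$ be the set of pairs $(f,x)\in Y\times c_{00}$ with both entries supported in $(n,\infty)$. Zero entries are allowed. Define
$$V_{Y,n}(\xi)=\inf_{\zeta\in\mathcal T_n(Y)}F(\xi+\zeta),\qquad V_Y(\xi)=\lim_nV_{Y,n}(\xi).$$
These functions are 1-Lipschitz and bounded above by $F$. The limit is nondecreasing, so it is uniform on compact sets by Dini's theorem. The function $V_Y$ is unchanged when $Y$ is replaced by a tail, and $V_Z\ge V_Y$ for $Z\subset Y$.

There is a block subspace $Y\subset Y_0$ such that
$$V_Z=V_Y\quad\text{for all block subspaces }Z\subset Y.\tag{8}$$
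To see this, let $(\xi_j)$ list a countable dense subset of $\mathcal E$, each element infinitely often. Choose $Y_j\subset Y_{j-1}$ with
$$V_{Y_j}(\xi_j)>\sup_{Z\subset Y_{j-1}}V_Z(\xi_j)-1/j.$$
Let $Y$ be spanned by a block sequence whose $j$th term lies in $Y_j$. Every block subspace $Z\subset Y$ has a tail in $Y_j$, so
$$V_Y(\xi_j)\le V_Z(\xi_j)\le V_{Y_j}(\xi_j)+1/j\le V_Y(\xi_j)+1/j.$$
This proves (8) by continuity. Fix this $Y$ and write $V=V_Y$.

We need two facts about $V$. First,
$$f\in c_{00},\quad V(f,x)<\varepsilon\quad\Longrightarrow\quad\|f\|<1+\varepsilon.\tag{9}$$
Indeed, there is $g>f$ with $\|f+g\|<1+\varepsilon$.

Second, there is $x_0\in c_{00}$ with
$$V(0,x_0)<\varepsilon.\tag{10}$$
To find it, choose $(f_k,x_k)\in\mathcal P$, $k\geq1$, with $(f_k)$ a block sequence in $Y$. Passing to a subsequence, assume that $x_k\to x$ weakly. For fixed $n$ and large $k$, the pair $(f_k,(n,\infty)(x_k-x))$ lies in the closure of $\mathcal T_n(Y)$. Hence
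$$V_{Y,n}(0,x)\le\|[1,n](x_k-x)\|\longrightarrow0.$$
Thus $V(0,x)=0$, and a finitely supported approximation of $x$ satisfies (10).

**Lemma 9.** *Suppose that $V(\xi)<\varepsilon$. For every $a>0$ and $n,N\in\mathbb N$ there is $\zeta=(f,x)\in\mathcal T_n(Y)$ satisfying one of the following:*

*(i) $\|f\|_{(N)}^*\le a$ and $F(\xi+\zeta)<\varepsilon$;*

*(ii) $\|f\|_{(N)}^*=a$ and $V(\xi+\zeta)<\varepsilon$.*

*Proof.* Choose $0<\delta\le a$ with $V(\xi)+4\delta<\varepsilon$. Put $R=\|\xi\|+3$, so that $F(\xi+\zeta)<1$ implies $\|\zeta\|\le R$.

By uniform convergence on compact sets, for each $t$ there is an integer $\gamma(t)>t$ such that
$$V(\xi+\zeta')\le V_{Y,\gamma(t)}(\xi+\zeta')+\delta\tag{11}$$
for every pair $\zeta'$ supported in $[1,t]$ with $\|\zeta'\|\le R$.

Fix an integer $L>R/(\theta\delta)$. Choose a normalized block sequence $(g_k)$ in $Y$, starting after $\max(n,L)$, such that at least $L$ disjoint intervals of the form $(t,\gamma(t)]$ lie between any two consecutive supports. Let $Z$ be given by Lemma 7 for $(g_k)$, $R$ and $\delta$.

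By (8), there is $(h,y)\in\mathcal T_n(Z)$ with
$$F(\xi+(h,y))<V(\xi)+\delta.$$
Then $\|(h,y)\|\le R$, so $h=\sum c_kg_k$ with all $|c_k|\le\delta$. If $\|h\|_{(N)}^*\le a$, then $\zeta=(h,y)$ satisfies (i).

Otherwise, let $k$ be the largest index with $\|\sum_{l\le k}c_lg_l\|_{(N)}^*\le a$. It exists because $|c_1|\le a$. Consider $L$ of the chosen intervals between $g_k$ and $g_{k+1}$. By (1), the norms of the restrictions of $y$ to them have sum at most $R/\theta$. So one of them, $J=(t,\gamma(t)]$, satisfies $\|Jy\|<\delta$.

Write
$$(h,y)=\zeta'+(0,Jy)+\zeta'',$$
where $\zeta'$ is supported before $J$ and $\zeta''$ after $J$. Then $\zeta'\in\mathcal T_n(Y)$, $\|\zeta'\|\le R$, and $\zeta''\in\mathcal T_{\gamma(t)}(Y)$. By (11),
$$V(\xi+\zeta')\le F(\xi+\zeta'+\zeta'')+\delta<V(\xi)+3\delta.$$
Choose $\tau\in[0,1]$ so that the first entry of $\zeta=\zeta'+(\tau c_{k+1}g_{k+1},0)$ has $\|\cdot\|_{(N)}^*$-norm exactly $a$. Since $\|\zeta-\zeta'\|\le\delta$, we have $V(\xi+\zeta)<V(\xi)+4\delta<\varepsilon$. This is (ii). ∎

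### 4.4. The upper bound

Let $\eta$ be given by Lemma 8. For each $j\ge1$, choose a finite set $D_j\subset[-\eta,\eta]\setminus\{0\}$ that is $\theta\varepsilon2^{-j}$-dense in $[-\eta,\eta]$. Put $\Sigma_j=D_1\times\dots\times D_j$. For $s\in\Sigma_j$, let $a(s)$ be its last entry, and let $s^-$ be the sequence with that entry removed.

We construct pairs $\zeta_s=(f_s,x_s)$ and put
$$\xi_\emptyset=(0,x_0),\qquad\xi_s=\xi_{s^-}+\zeta_s.$$
Each sequence $s$ will be declared *active* or *finished*. Active sequences will satisfy $V(\xi_s)<\varepsilon$, and finished sequences will satisfy $F(\xi_s)<\varepsilon$. The empty sequence is active, by (10).

Choose $M_0\ge1$ beyond the support of $x_0$. Given $M_{j-1}$, put
$$m_j=2M_{j-1}(|\Sigma_j|+1),$$
and treat the elements $s\in\Sigma_j$ one at a time.

- If $s^-$ is finished, put $\zeta_s=0$ and declare $s$ finished.
- If $s^-$ is active, obtain $\zeta_s$ from Lemma 9 with $\xi=\xi_{s^-}$, $a=|a(s)|$, $N=M_{j-1}$, and $n\ge m_j$ beyond all supports chosen so far. Declare $s$ finished if (i) holds, and active otherwise.

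Then choose a unit vector $h_j\in Y$ beyond $m_j$ and beyond all supports chosen so far. Put $M_j=\max\operatorname{supp}h_j$ and
$$g_j=h_j+\sum_{s\in\Sigma_j}\frac{f_s}{a(s)}\in Y.$$

The intervals $I_j=[m_j,M_j]$ are lacunary. The vector $g_j$ is a sum of at most $|\Sigma_j|+1$ successive vectors supported in $I_j$, each of $\|\cdot\|^*_{(M_{j-1})}$-norm at most $1$. By (1), for every $x\in T_\theta$,
$$|g_j(x)|\le\|I_jx\|_{(m_j)}\le\theta^{-1}\|x\|.$$
Therefore
$$1\le\|g_j\|\le1/\theta.\tag{12}$$

Put $\kappa=\theta^{-1}\big((1+\varepsilon)^2+\varepsilon\big)$.

**Claim.** *If $s=(a_1,\dots,a_k)\in\Sigma_k$ and $g=\sum_{j\le k}a_jg_j$ has $\|g\|>\kappa$, then*
$$\nu(g)\ge1-3\varepsilon-\varepsilon\|g\|.$$

*Proof.* Let $s|j$ be the initial segment of $s$ of length $j$. Then $\xi_s=(f,x)$, where
$$f=\sum_{j\le k}f_{s|j},\qquad x=x_0+\sum_{j\le k}x_{s|j}.$$
Since $V\le F$, (9) gives $\|f\|<1+\varepsilon$ whether $s$ is active or finished.

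Suppose that $s$ is active. Then all its initial segments are active, so by (12),
$$\|\theta a_jg_j\|\le|a_j|=\|f_{s|j}\|_{(M_{j-1})}^*\le\eta.$$
Lemma 8 gives $\theta\|g\|\le(1+\varepsilon)^2+\varepsilon$, contrary to $\|g\|>\kappa$.

Thus $s$ is finished, and there is $(f',x')\in\mathcal P$ with $\|f-f'\|+\|x-x'\|<\varepsilon$. It follows that
$$f(x)\ge f'(x')-(1+\varepsilon)\varepsilon\ge1-3\varepsilon.$$
The difference $g-f$ is a linear combination of the vectors $h_j$ and of vectors $f_\sigma$ for which $\sigma$ is not an initial segment of $s$. By construction, their supports are disjoint from that of $x$. Hence $g(x)=f(x)$. Since $x'\in\Phi$,
$$\nu(g)\ge g(x')\ge g(x)-\varepsilon\|g\|\ge1-3\varepsilon-\varepsilon\|g\|.\qquad∎$$

Apply Lemma 7 to $(g_j)$ with $R=\kappa+2\varepsilon$ and $\delta=\eta$, obtaining a block subspace $Z$. Let $h=\sum_{j\le k}b_jg_j\in Z$ have norm $\kappa+2\varepsilon$. Then $|b_j|\le\eta$, so we can choose $a_j\in D_j$ with $|a_j-b_j|\le\theta\varepsilon2^{-j}$.

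By (12), the vector $g=\sum_{j\le k}a_jg_j$ satisfies $\|g-h\|\le\varepsilon$. So $\kappa<\|g\|\le\kappa+3\varepsilon$, and the Claim gives
$$\nu(h)\ge1-4\varepsilon-\varepsilon(\kappa+3\varepsilon).$$
By homogeneity,
$$\frac{1-4\varepsilon-\varepsilon(\kappa+3\varepsilon)}{\kappa+2\varepsilon}\,\|h\|\le\nu(h)\le\|h\|\qquad\text{for all }h\in Z.$$

The constant on the left tends to $\theta$ as $\varepsilon\to0$. Thus no equivalent norm distorts a block subspace of $T_\theta^*$ by more than $1/\theta$. Every infinite-dimensional closed subspace $X\subset T_\theta^*$ contains almost isometric copies of block subspaces, so $d(X)\le1/\theta$. Together with Section 4.1, this proves Theorem B. ∎
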